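\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Nod}{\textup{NodCross}}
\newcommand{\Circ}{\textup{Circ}}
\newcommand{\Id}{\textup{Id}}
\newcommand{\Var}{\textup{Var}}
\newcommand{\Cov}{\textup{Cov}}
\newcommand{\eps}{\varepsilon}

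\title{\textbf{\Large Macroscopic nodal lines for the random plane wave\\ and for random spherical harmonics}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove crossing estimates for the nodal lines of the random plane wave, with constants that do not depend on the scale. Rectangles of any fixed aspect ratio larger than $1$ are crossed in the short direction by a nodal line with probability bounded away from $0$. Along a sequence of scales, slightly elongated rectangles are also crossed in the long direction. A random spherical harmonic has a nodal line of diameter at least $\eps$ outside an event of probability $Ce^{-c/\eps}$, uniformly in its degree. The correlations of these fields are neither positive nor summable. We use instead a mixing estimate that holds for arbitrary local events and is uniform in their size. We do not prove that the nodal lines of the random plane wave are bounded, but we show that this would follow from the divergence of a series of circuit probabilities.
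\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Let $f$ be the monochromatic random wave in $\R^d$, that is, the centered stationary Gaussian field whose spectral measure is uniform on the unit sphere. Two different behaviours have been predicted for its nodal set $\{f=0\}$. For $d\ge3$, Sarnak conjectured that it has an unbounded component. Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{DRRV} proved the corresponding statement for a class of fields with positive and rapidly decaying correlations. For $d=2$, where $f$ is called the \emph{random plane wave}, Bogomolny and Schmit \cite{BS02,BS07} predicted that nodal lines resemble the interfaces of critical Bernoulli percolation. They should all be bounded, and yet macroscopic ones should appear at every scale with a probability that does not tend to $0$.

\medskip

For planar fields with positive correlations, much of this picture is known. Boundedness is due to Alexander \cite{Alex}, and box-crossing estimates were obtained by Beffara and Gayet \cite{BG} and then in increasing generality, see \cite{KT,M2}. The covariance $J_0(|x-y|)$ of the random plane wave changes sign and decays only like $|x-y|^{-1/2}$, so these arguments do not apply to it. Muirhead, Rivera and Vanneuville \cite{MRVK} proved that $\{f\ge\ell\}$ percolates if $\ell<0$ and does not if $\ell>0$; see \cite{MW} for the sphere. Their proof perturbs the level and leaves the nodal set itself out of reach. The present paper is about the level $0$.

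\subsection{Crossing estimates for the nodal lines of the random plane wave}

In this subsection $f$ is the random plane wave and $B(R)$ is the closed disc of radius $R$ centered at $0$. For $a,b>0$, let $\Nod(a,b)$ be the event that $\{f=0\}\cap([0,a]\times[0,b])$ contains a path from $\{0\}\times[0,b]$ to $\{a\}\times[0,b]$.

\begin{theorem}\label{thm:cross}
The following holds for the random plane wave.
\begin{itemize}
\item[i)] For every $\rho>1$ there exists $c>0$ such that $\Pro[\Nod(R,\rho R)]\ge c$ for all $R\ge1$.
\item[ii)] For every $\eps\in(0,1)$ there exist $\rho>1$ and $c,R_0>0$ such that, for all $R\ge R_0$, some $s\in[R^{1-\eps},R]$ satisfies $\Pro[\Nod(\rho s,s)]\ge c$.
\end{itemize}
\end{theorem}

By duality, $\{f\ge0\}$ crosses a square with probability $1/2$. This does not give Item i), because a long nodal line requires long paths of \emph{both} signs in the same sample. Item ii) goes past the aspect ratio that duality controls. To our knowledge it is new even with $\{f\ge0\}$ in place of $\{f=0\}$. Both items rest on the next estimate.

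\begin{theorem}\label{thm:plane}
There exist $c,C>0$ such that, for all $1\le r\le R$,
\[
\Pro\big[\text{every component of $\{f=0\}\cap B(R)$ has diameter less than $r$}\big]\le Ce^{-cR/r}.
\]
\end{theorem}

\begin{corollary}\label{cor:arm}
There exists $c>0$ such that, for all $R\ge1$, the probability that $\{f=0\}$ connects $B(1)$ to $\partial B(R)$ is at least $c/R$.
\end{corollary}

This is the bound obtained in \cite{M2} for a class of positively correlated fields.

\medskip

These results fall short of the Bogomolny--Schmit prediction in two ways. We do not obtain crossings in the long direction for all aspect ratios, and we do not prove the following conjecture, stated in \cite{MRVK}.

\begin{conjecture}\label{conj}
Almost surely, all the nodal lines of the random plane wave are bounded.
\end{conjecture}

Our method does weaken what is needed to prove it. Let $\Circ(R,\rho)$ be the event that $\{f\ge0\}$ contains a closed path in $B(\rho R)\setminus B(R)$ with non-zero winding number around $0$.

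\begin{proposition}\label{prop:criterion}
If $\sum_{j\ge1}\Pro[\Circ(2^j,\rho)]=\infty$ for some $\rho>1$, then a.s.\ all the components of $\{f\ge0\}$ and of $\{f\le0\}$ are bounded, and Conjecture \ref{conj} holds.
\end{proposition}

\subsection{Extension to the sphere and a general mixing estimate}

For $n\ge1$, let $f_n$ be the random spherical harmonic of degree $n$. It is the centered Gaussian field on $\mathbb S^2$ with covariance $P_n(\cos\textup{dist}(x,y))$, where $P_n$ is the Legendre polynomial.

\begin{theorem}\label{thm:sphere}
There exist $c,C>0$ such that, for all $n\ge1$ and $\eps\in[1/n,1]$,
\[
\Pro\big[\text{every component of $\{f_n=0\}$ has diameter less than $\eps$}\big]\le Ce^{-c/\eps}.
\]
\end{theorem}

For odd $n$, the identity $f_n(-x)=-f_n(x)$ already forces a macroscopic nodal line. For even $n$ there is no such reason.

\medskip

Theorems \ref{thm:plane} and \ref{thm:sphere} come from one estimate, which we state in either of the two following settings.
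\begin{itemize}[noitemsep]
\item $\M=\R^2$, $f$ is the random plane wave, $R>0$, and $\nu$ is the uniform probability measure on $B(R)$.
\item $\M$ is the sphere of radius $n+1/2$, $f$ is $f_n$ dilated accordingly, $R=n$, and $\nu$ is the uniform probability measure on $\M$.
\end{itemize}
Fix a base point $o\in\M$ and write $B(x,r)$ for the closed geodesic disc. On the sphere, we always assume that $r\le n$. Let $A$ be a Borel set of continuous functions on $B(o,r)$ that is invariant under the rotations around $o$. We say that $A$ \emph{occurs at $x$} if $f\circ g\in A$, where $g$ is a direct isometry that sends $o$ to $x$. Let $A^+$ be the set of functions at uniform distance at most $2e^{-r}$ from $A$.

\begin{theorem}\label{thm:mixing}
There exists an absolute constant $c>0$ such that, for all $r\ge1$, all $A$ as above and all $t\in(0,1]$,
\[
\Pro\Big[\nu\{x:A\text{ occurs at }x\}>\Pro[f\in A^+]+t+6e^{-2r}\Big]\le2\exp\Big(-c\,t^2\,\frac Rr\Big).
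\]
\end{theorem}

The bound depends on the two scales only through their ratio, and $A$ need not be monotone. Some enlargement of $A$ is unavoidable: since $f$ is analytic, its exact values on one disc determine it everywhere. What matters is that the enlargement is exponentially small, so that it has no effect on percolation events. By comparison, Muirhead's general decoupling inequality \cite{M1} needs a change of level much larger than $r^{-1/4}$ to decouple two discs of radius $r$ at a distance of order $r$. This is far outside the predicted critical window, whose width is $r^{-3/4}$.

For $r$ of order $1$, Theorem \ref{thm:mixing} is close to the exponential concentration proved by Nazarov and Sodin \cite{NS} for the number of nodal domains. We use their idea of bounding the number of discs where an approximation fails by a quadratic form. A remark in \cite{M1}, attributed to Rivera, also uses decoupling without a change of level for monochromatic waves, in order to show that their phase transition is non-trivial.

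\subsection{Strategy of the proof}

\textbf{Counting degrees of freedom.} One may think of a monochromatic wave as a superposition of independent beams that travel along straight lines; see \cite{GPS} for related large-scale behaviour of local observables. A disc of radius $r$ is crossed by about $r$ beams, and a given beam meets only a fraction $r/R$ of the discs of radius $r$ inside $B(R)$. To make this rigorous, we show that on $B(x,r)$ the field is exponentially close to its projection on a subspace of dimension $O(r)$, and that the average of these projections over $x$ is at most $C(r/R)\,\Id$. The Brascamp--Lieb inequality \cite{BL} turns this operator bound into Theorem \ref{thm:mixing}.

\medskip

\textbf{The sign symmetry is not broken.} By duality, a disc of radius $r$ contains a positive path of diameter of order $r$ with probability at least about $1/2$, and likewise a negative path. By Theorem \ref{thm:mixing}, both kinds of path are very likely to appear in $B(R)$. They are separated by a nodal line of diameter of order $r$. This gives Theorems \ref{thm:plane} and \ref{thm:sphere}, and then Item i) of Theorem \ref{thm:cross}.

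\medskip

\textbf{The long direction.} Here we follow an idea of Bollob\'as and Riordan \cite{BR}. If slightly elongated rectangles are rarely crossed lengthwise, then paths must fold back on themselves many times at each scale, and they end up being too long to fit in the space available. We need to know that a path cannot avoid this by staying in the rare discs where folding fails. Discs along a common line share a beam, so the usual independence argument is not available. We show instead that three discs that are \emph{not} aligned satisfy a non-trivial Brascamp--Lieb inequality. This suffices, because a folded path cannot stay close to a line. In \cite{BR}, the Harris inequality then gives all aspect ratios. We have no substitute for that step.

\medskip

\textbf{Organization of the paper.} Section \ref{sec:prelim} contains the notation and three preliminary lemmas. Theorem \ref{thm:mixing} and the inequality for three discs are proved in Section \ref{sec:mixing}. Section \ref{sec:macro} deduces the existence of macroscopic nodal lines. Item ii) of Theorem \ref{thm:cross} is proved in Section \ref{sec:long} and Proposition \ref{prop:criterion} in Section \ref{sec:criterion}.

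\section{Notations and preliminary properties}\label{sec:prelim}

Unless stated otherwise, $c$ and $C$ are positive absolute constants; in particular they do not depend on $n$. A path is a continuous map defined on a compact interval, and a sub-path is a restriction to a sub-interval, run in either direction. Almost surely $f$ is analytic and $\{f=0\}$ is a smooth curve \cite[Chapter 6]{AW}, so the components of its intersection with a fixed disc are arcs, loops or points.

\subsection{Polar expansions and other notations}

Let $H$ be the Cameron--Martin space of $f$. In the plane, it consists of the functions
\[
h(x)=\int_{\mathbb S^1}e^{ix\cdot\theta}\varphi_h(\theta)\,\sigma(d\theta),\qquad \varphi_h\in L^2(\sigma),\quad\varphi_h(-\theta)=\overline{\varphi_h(\theta)},
\]
where $\sigma$ is the uniform probability measure, and $\|h\|=\|\varphi_h\|_{L^2(\sigma)}$. On the sphere, it is the space of real spherical harmonics of degree $n$, and $\|h\|^2$ is $2n+1$ times the mean of $h^2$. In both cases isometries of $\M$ act on $H$ by orthogonal maps, and $f$ is the standard Gaussian vector of $H$. In particular, if $P$ is an orthogonal projection of finite rank, then $Pf$ is a standard Gaussian vector in the range of $P$.

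\medskip

Let $(t,\alpha)$ be geodesic polar coordinates around a point $x$. The functions
\[
e^x_0=u_0(t),\qquad e^x_m=\sqrt2\,u_m(t)\cos m\alpha,\qquad e^x_{-m}=\sqrt2\,u_m(t)\sin m\alpha\qquad(m\ge1)
\]
form an orthonormal basis of $H$. In the plane, $u_m$ is the Bessel function $J_m$. On the sphere, only the indices $m\le n$ appear, and
\[
u_m(t)=\sqrt{\frac{(n-m)!}{(n+m)!}}\;\sin^m\vartheta\;P_n^{(m)}(\cos\vartheta),\qquad\vartheta=\frac t{n+1/2}.
\]
In both cases
\begin{equation}\label{eq:bessel}
|u_m(t)|\le\frac{(t/2)^m}{m!}.
\end{equation}
This is classical for $J_m$. On the sphere, it follows from $|P_n^{(m)}|\le P_n^{(m)}(1)=\frac{(n+m)!}{2^mm!(n-m)!}$ on $[-1,1]$ and from $\frac{(n+m)!}{(n-m)!}=\prod_{i=1}^m(n+i)(n+1-i)\le(n+\frac12)^{2m}$.

For $m\ge0$, let $Q^x_m$ be the orthogonal projection on the span of $e^x_m$ and $e^x_{-m}$; on the sphere, set $Q^x_m=0$ for $m>n$. Given $r\ge1$, we put
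\[
k=k(r)=\lceil4r\rceil,\qquad \Pi_{x,r}=\sum_{m=0}^{k}Q^x_m,\qquad f_{x,r}=\Pi_{x,r}f,\qquad\Delta_{x,r}=\sup_{B(x,r)}|f-f_{x,r}|.
\]
None of these objects depends on the choice of the direction $\alpha=0$.

\begin{lemma}\label{lem:approx}
For all $x$ and all $r\ge1$,
\[
\Delta_{x,r}^2\le2e^{-k}\sum_{m>k}e^{-m}\|Q^x_mf\|^2\qquad\text{and}\qquad\Pro[\Delta_{x,r}>e^{-r}]\le4e^{-6r}.
\]
\end{lemma}

\begin{proof}
If $t\le r$ and $m>k$, then \eqref{eq:bessel} gives $|u_m(t)|\le(er/2m)^m\le(e/8)^m\le e^{-m}$. Hence $\Delta_{x,r}\le\sqrt2\sum_{m>k}e^{-m}\|Q_m^xf\|$. The first claim follows from the Cauchy--Schwarz inequality, since $\sum_{m>k}e^{-m}\le e^{-k}$. It implies $\E[\Delta_{x,r}^2]\le4e^{-2k}\le4e^{-8r}$, and Markov's inequality gives the second.
\end{proof}

\subsection{The Gaussian Brascamp--Lieb inequality}

We use the following classical inequality. Its short proof is recalled in Appendix \ref{app:BL}.

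\begin{lemma}\label{lem:BL}
Let $\Pi_1,\dots,\Pi_N$ be orthogonal projections of finite rank on $H$, and let $c_1,\dots,c_N>0$ satisfy $\sum_ic_i\Pi_i\le\Id$. Then, for all bounded non-negative Borel functions $g_i$,
\[
\E\Big[\prod_ig_i(\Pi_if)^{c_i}\Big]\le\prod_i\E[g_i(\Pi_if)]^{c_i}.
\]
\end{lemma}

\subsection{Moving paths between nearby levels}

The next lemma says that changing the level by a large negative power of the scale does not affect connections. Two paths are \emph{$1$-close} if they have the same time interval and are at distance at most $1$ at all times.

\begin{lemma}\label{lem:flow}
Let $x\in\M$ and $r\ge4$. Outside an event of probability at most $Cr^{-2}$, the following holds.
\begin{itemize}[noitemsep]
\item[i)] Every path in $\{f\ge-r^{-9}\}\cap B(x,r-1)$ is $1$-close to a path in $\{f\ge r^{-9}\}$, which is closed if the first one is.
\item[ii)] Every path in $\{|f|\le r^{-9}\}\cap B(x,r-1)$ is $1$-close to a path in $\{f=0\}$.
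\end{itemize}
\end{lemma}

\begin{proof}
Let $w=|f|+|\nabla f|$. We first show that $w>r^{-8}$ on $B(x,r)$ outside an event of probability $Cr^{-2}$. Since $f$ is a Laplace eigenfunction with eigenvalue at most $1$, interior elliptic estimates give
\[
\E\Big[\sup_{B(y,1)}(|\nabla f|+|\nabla^2f|)^2\Big]\le C\,\E\Big[\int_{B(y,2)}f^2\Big]\le C.
\]
By a union bound over $O(r^2)$ unit discs, $|\nabla f|+|\nabla^2f|\le r^2$ on $B(x,r+1)$ outside an event of probability $Cr^{-2}$. If this bound holds and $w(y)\le r^{-8}$ for some $y\in B(x,r)$, then $w\le2r^{-8}$ on $B(y,r^{-10})$. So the set $\{w\le2r^{-8}\}\cap B(x,r+1)$ has area at least $cr^{-20}$. The vector $(f(y),\nabla f(y))$ has three independent coordinates with variances at least $4/9$, so the expected area of this set is at most $Cr^2\cdot r^{-24}$. Markov's inequality gives the claim.

Now assume that $w>r^{-8}$ on $B(x,r)$. On $\{|f|\le r^{-9}\}\cap B(x,r)$, the vector field $\nabla f/|\nabla f|^2$ has norm at most $2r^8$, and $f$ increases at unit speed along its flow $\Phi$. In time $2r^{-9}$, this flow moves a point by at most $4/r\le1$. For i), compose the path with the continuous map $y\mapsto\Phi_{(r^{-9}-f(y))_+}(y)$. For ii), compose it with $y\mapsto\Phi_{-f(y)}(y)$.
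\end{proof}

\section{Discs share few degrees of freedom}\label{sec:mixing}

\subsection{Averaging the projections}

\begin{lemma}\label{lem:frame}
There exists an absolute constant $C_0$ such that, for every $m\ge0$,
\[
\int Q^x_m\,\nu(dx)\le\frac{C_0}R\,\Id.
\]
\end{lemma}

\begin{proof}
On the sphere, the left-hand side is a symmetric operator that commutes with all rotations. Since rotations act irreducibly on $H$, it is a multiple of the identity. Its trace is at most $2$ and $\dim H=2n+1$, which gives the result.

In the plane, this is a form of the Agmon--H\"ormander bound \cite{AH}. Let $m\in\Z$ and $h\in H$. By the Jacobi--Anger formula, the density $\varphi_{e^0_m}$ has modulus at most $\sqrt2$. Translating by $x$ multiplies it by $e^{-ix\cdot\theta}$. Therefore
\[
\langle h,e^x_m\rangle=\int e^{ix\cdot\theta}\psi(\theta)\,\sigma(d\theta),\qquad\text{where }\psi=\varphi_h\,\overline{\varphi_{e^0_m}}\text{ and }\|\psi\|^2_{L^2(\sigma)}\le2\|h\|^2.
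\]
We bound the indicator function of $B(R)$ by $e^{1/2}e^{-|x|^2/2R^2}$ and integrate in $x$. This gives
\[
\int\langle h,e^x_m\rangle^2\,\nu(dx)\le2e^{1/2}\iint|\psi(\theta)||\psi(\theta')|\,e^{-R^2|\theta-\theta'|^2/2}\,\sigma(d\theta)\sigma(d\theta')\le\frac CR\|h\|^2,
\]
where the last step uses $2|\psi(\theta)||\psi(\theta')|\le|\psi(\theta)|^2+|\psi(\theta')|^2$ and $\int e^{-R^2|\theta-\theta'|^2/2}\sigma(d\theta')\le C/R$. Summing over $\pm m$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:average}
Let $r\ge1$ and $\lambda=6C_0r/R$. Let $F$ be a bounded Borel function on the space of continuous functions on $B(o,r)$, invariant under the rotations around $o$. Put $G(x)=F(f_{x,r}\circ g)$, where $g$ is a direct isometry that sends $o$ to $x$. Then
\begin{equation}\label{eq:laplace}
\log\E\Big[\exp\Big(\frac1\lambda\int G\,d\nu\Big)\Big]\le\frac1\lambda\log\E\big[e^{G(o)}\big]
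\end{equation}
and
\begin{equation}\label{eq:variance}
\Var\Big(\int G\,d\nu\Big)\le\lambda\,\Var(G(o)).
\end{equation}
\end{proposition}

\begin{proof}
Since $k+1\le6r$, Lemma \ref{lem:frame} gives $\int\Pi_{x,r}\,\nu(dx)\le\lambda\,\Id$. Let $x_1,x_2,\dots$ be independent points of law $\nu$, independent of $f$, and let $\lambda'>\lambda$. By the law of large numbers in the space of Hilbert--Schmidt operators, a.s.\ $\frac1N\sum_{i\le N}\Pi_{x_i,r}\le\lambda'\,\Id$ for all large $N$. The law of $G(x)$ does not depend on $x$. So Lemma \ref{lem:BL}, applied conditionally on the points with $c_i=1/(N\lambda')$, gives
\[
\E\Big[\exp\Big(\frac1{N\lambda'}\sum_{i\le N}G(x_i)\Big)\,\Big|\,(x_i)_i\Big]\le\E\big[e^{G(o)}\big]^{1/\lambda'}.
\]
Almost surely, $\frac1N\sum_{i\le N}G(x_i)\to\int G\,d\nu$. We let $N\to\infty$ and then $\lambda'\downarrow\lambda$, and obtain \eqref{eq:laplace} by dominated convergence. To get \eqref{eq:variance}, apply \eqref{eq:laplace} to $s(F-\E[G(o)])$ and compare the terms of order $s^2$ as $s\to0$.
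\end{proof}

\subsection{Proof of Theorem \ref{thm:mixing}}

Let $F$ be the indicator function of the set of functions at uniform distance at most $e^{-r}$ from $A$. Define $G$ as in Proposition \ref{prop:average} and let $p=\E[G(o)]$. If $A$ occurs at $x$ and $\Delta_{x,r}\le e^{-r}$, then $G(x)=1$. If $G(o)=1$ and $\Delta_{o,r}\le e^{-r}$, then $f\in A^+$. Together with Lemma \ref{lem:approx}, this yields
\begin{equation}\label{eq:split}
\nu\{x:A\text{ occurs at }x\}\le\int G\,d\nu+\nu\{x:\Delta_{x,r}>e^{-r}\},\qquad p\le\Pro[f\in A^+]+4e^{-6r}.
\end{equation}

\medskip

\textbf{The main term.} Hoeffding's lemma gives $\log\E[e^{s(G(o)-p)}]\le s^2/8$. We apply \eqref{eq:laplace} to $s(F-p)$ with $s=4t$, and use Markov's inequality:
\begin{equation}\label{eq:main}
\Pro\Big[\int G\,d\nu>p+t\Big]\le e^{-2t^2/\lambda}=\exp\Big(-\frac{t^2R}{3C_0r}\Big).
\end{equation}

\medskip

\textbf{The error term.} Consider the random variable
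\[
Y=\sum_{m>k}e^{-m}\int\|Q^x_mf\|^2\,\nu(dx).
\]
It is the Gaussian quadratic form associated with the non-negative operator $\sum_{m>k}e^{-m}\int Q^x_m\,d\nu$. The eigenvalues $\tau_i$ of this operator satisfy $\sum_i\tau_i\le2e^{-k}\le1/4$, and $\tau_i\le C_0/R$ by Lemma \ref{lem:frame}. Let $s=R/(4C_0)$. Since $(1-v)^{-1/2}\le e^v$ for $v\in[0,1/2]$,
\[
\E[e^{sY}]=\prod_i(1-2s\tau_i)^{-1/2}\le e^{s/2},\qquad\text{so}\qquad\Pro[Y>1]\le e^{-R/(8C_0)}.
\]
If $Y\le1$, Lemma \ref{lem:approx} gives $\int\Delta_{x,r}^2\,d\nu\le2e^{-4r}$, hence $\nu\{x:\Delta_{x,r}>e^{-r}\}\le2e^{-2r}$. Combined with \eqref{eq:split} and \eqref{eq:main}, this proves the theorem. \qed

\subsection{Three discs that are not aligned}

In this subsection $\M=\R^2$. The \emph{width} of a triangle is the smallest width of a strip that contains it. It equals the altitude to the longest side.

\begin{lemma}\label{lem:three}
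Let $r\ge1$, $k=k(r)$ and $\Lambda\ge1$. Let $x_1,x_2,x_3$ be the vertices of a triangle with sides at most $\Lambda k$ and width at least $50k$. If each event $E_i$ is measurable with respect to $f_{x_i,r}$, then
\[
\Pro[E_1\cap E_2\cap E_3]\le\big(\Pro[E_1]\,\Pro[E_2]\,\Pro[E_3]\big)^{1/(3-\Lambda^{-2})}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:BL}, it is enough to show that $\sum_i\Pi_{x_i,r}\le(3-\Lambda^{-2})\,\Id$. Let $h\in H$ be a unit vector and let $b=\max_i\|h-\Pi_{x_i,r}h\|$. Since $\sum_i\|\Pi_{x_i,r}h\|^2\le3-b^2$, we need to prove that $b\ge1/\Lambda$.

Let $t=1/(\Lambda k)$, and let $U_i$ be the action on $H$ of the rotation of angle $t$ around $x_i$. On the range of $Q^{x_i}_m$, the map $U_i$ is a rotation of angle $\pm mt$. Therefore
\[
\|U_ih-h\|\le kt+2b.
\]
For $j\in\{2,3\}$, the map $U_1^{-1}U_j$ is the action of a translation. It multiplies $\varphi_h$ by $e^{iw_j\cdot\theta}$, where $w_j=2\sin(t/2)\,O(x_j-x_1)$ and $O$ is a rotation matrix that does not depend on $j$. Hence
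\begin{equation}\label{eq:translate}
\big\|(e^{iw_j\cdot\theta}-1)\varphi_h\big\|_{L^2(\sigma)}=\|U_jh-U_1h\|\le2kt+4b.
\end{equation}
The projection of the triangle on any line has length at least $50k$. So, for every unit vector $\theta$,
\[
|w_2\cdot\theta|+|w_3\cdot\theta|\ge2\sin(t/2)\cdot50k\ge\frac{100}\pi\,kt.
\]
Moreover $|w_j|\le1$, and $|e^{iv}-1|\ge2|v|/\pi$ for $|v|\le\pi$. It follows that, for every $\theta$,
\[
|e^{iw_2\cdot\theta}-1|^2+|e^{iw_3\cdot\theta}-1|^2\ge\Big(\frac{100}{\pi^2}kt\Big)^2\ge2\,(7kt)^2.
\]
We integrate this against $|\varphi_h|^2d\sigma$ and find that the left-hand side of \eqref{eq:translate} is at least $7kt$ for some $j$. Thus $b\ge kt=1/\Lambda$.
\end{proof}

\section{Existence of macroscopic nodal lines}\label{sec:macro}

\subsection{Long paths of both signs}

\begin{lemma}\label{lem:signs}
There exist absolute constants $r_*,c>0$ such that the following holds for $r\ge r_*$. With probability at least $1-4e^{-cR/r}$, each of the sets $\{f>0\}$ and $\{f<0\}$ contains a path of diameter larger than $r/3$ that is included in $B(x,r)$ for some $x$ in the support of $\nu$.
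\end{lemma}

\begin{proof}
Let $A$ be the set of continuous functions $u$ on $B(o,r)$ such that every path in $\{u>0\}$ has diameter at most $r/3$. This set is closed and invariant under rotations.

Consider the closed annulus around $o$ with radii $r/4$ and $3r/4$. Either a component of $\{f\ge0\}$ in this annulus meets both boundary circles, or $\{f<0\}$ contains a circuit that separates them. So at least one of the sets $\{f\ge-r^{-9}\}$ and $\{f\le r^{-9}\}$ contains a path of diameter at least $r/2$ in $B(o,3r/4)$. Since $f$ and $-f$ have the same law, the first set does so with probability at least $1/2$. By Lemma \ref{lem:flow}, with probability at least $1/2-Cr^{-2}$, the set $\{f\ge r^{-9}\}\cap B(o,r)$ contains a path of diameter at least $r/2-2$.

We choose $r_*$ such that, for $r\ge r_*$, we have $r/2-2>r/3$, $r^{-9}>2e^{-r}$ and $Cr^{-2}+6e^{-2r}\le1/8$. When the above path exists, $f\notin A^+$. Hence $\Pro[f\in A^+]+6e^{-2r}\le5/8$. By Theorem \ref{thm:mixing} with $t=1/4$, outside an event of probability $2e^{-cR/r}$, the set of points at which $A$ occurs has $\nu$-measure at most $7/8$. Any other point of the support of $\nu$ gives the desired positive path. The same argument applies to $-f$.
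\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Let $r'=\max(r_*,6r)$. By increasing $C$, we can assume that $R\ge2r'$. We apply Lemma \ref{lem:signs} with radius $r'$ and with $\nu$ uniform on $B(R/2)$. With probability at least $1-4e^{-cR/r}$, the disc $B(R)$ contains a positive path and a negative path, both of diameter larger than $2r$. Lemma \ref{lem:top} then gives a component of $\{f=0\}\cap B(R)$ of diameter at least $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
We work on the sphere of radius $n+1/2$ and let $r=\max(r_*,6\eps(n+1/2))$. If $r>n$, then $\eps$ is bounded below by an absolute constant, and the result holds by increasing $C$. Otherwise $n/r\ge c/\eps$, because $\eps\ge1/n$. Lemmas \ref{lem:signs} and \ref{lem:top} give, with probability at least $1-4e^{-c/\eps}$, a nodal component of diameter at least $r/6\ge\eps(n+1/2)$.
\end{proof}

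\subsection{Crossings in the short direction}

From now on, $f$ is the random plane wave. By Theorem \ref{thm:plane}, there is an absolute constant $M$ such that, for every $D\ge1$,
\begin{equation}\label{eq:half}
\Pro\big[\{f=0\}\cap B(MD)\text{ contains an injective path of diameter exactly }D\big]\ge1/2.
\end{equation}

\begin{proof}[Proof of Item i) of Theorem \ref{thm:cross}]
Let $D=\sqrt\rho\,R$. Consider a path of diameter $D$ and two of its points $a,b$ at distance $D$. The path lies between the two lines orthogonal to $[a,b]$ through $a$ and $b$, and its extent in the direction of these lines is at most $D$. So it is contained in a square of side $D$, and it joins two opposite sides of this square.

Since $R<D<\rho R$, the path crosses in the short direction the $R\times\rho R$ rectangle with the same center and the same axes. This remains true if each point of the rectangle is moved by at most $c(\rho)R$ under an isometry. Consequently, there is a deterministic family of at most $C(\rho)$ rectangles of size $R\times\rho R$ such that every path of diameter $D$ in $B(MD)$ crosses one of them in the short direction. We conclude by \eqref{eq:half}, a union bound and the invariance of $f$ under isometries.
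\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:arm}]
A path of diameter $4R$ meets $B(x,1)$ for at least $2R$ points $x\in\Z^2$, since these discs cover it. For each such $x$, it also meets $\partial B(x,R)$. By \eqref{eq:half}, the expected number of $x\in\Z^2\cap B(4MR+1)$ such that $\{f=0\}$ connects $B(x,1)$ to $\partial B(x,R)$ is at least $R$. The result follows by stationarity.
\end{proof}

\section{Crossings in the long direction}\label{sec:long}

In this section we prove Item ii) of Theorem \ref{thm:cross}.

\subsection{Straight paths and folded paths}

\begin{definition}
Let $\eta\in(0,1/2]$. A path of diameter $D>0$ is \emph{$\eta$-straight} if it is contained in a strip of width $D/(1+\eta)$ that is parallel to a segment joining two of its points at distance $D$.
\end{definition}

We need three deterministic facts.

\begin{lemma}\label{lem:net}
For every $\eta\in(0,1/2]$, there exist $\beta>0$ and a finite family $\mathcal R$ of rectangles, each of size $(1+\eta/2)s\times s$ for some $s\in[1/10,1]$, with the following property. Let $\gamma\subset B(2)$ be an $\eta$-straight path with diameter in $[1/6,1]$. Then every path at uniform distance at most $\beta$ from $\gamma$ crosses a rectangle of $\mathcal R$ in the long direction.
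\end{lemma}

\begin{proof}
If $\gamma$ has diameter $D$, then it lies in a rectangle of size $D\times D/(1+\eta)$ and joins its two short sides. Let $s=D/(1+3\eta/4)$. The rectangle of size $(1+\eta/2)s\times s$ with the same center and the same axes is shorter and wider than the previous one, by margins of at least $c\eta$. So it is crossed in the long direction, and this is stable under perturbations of size $c\eta$ of the rectangle and of the path. Take for $\mathcal R$ a sufficiently fine net in the compact set of possible rectangles.
\end{proof}

\begin{lemma}\label{lem:strip}
Let $\eta\in(0,1/2]$. A path of diameter $D$ that stays within distance $D/6$ of a line is $\eta$-straight.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector along the line, $v$ a unit vector along a diameter of the path, and $e^\perp,v^\perp$ their rotations by $\pi/2$. Any two points $y,z$ of the path satisfy $|(y-z)\cdot e^\perp|\le D/3$. In particular $|e\cdot v^\perp|=|v\cdot e^\perp|\le1/3$. Therefore
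\[
|(y-z)\cdot v^\perp|\le|(y-z)\cdot e^\perp|+D\,|e\cdot v^\perp|\le2D/3\le D/(1+\eta).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:fold}
Let $N\ge1$ and $\eta\in(0,1/2]$ satisfy $(1+\eta)^N\le2$. Let $\gamma$ be a path of diameter $r$ that has no $\eta$-straight sub-path of diameter at least $r/6$. Then $\gamma$ has $N$ sub-paths of diameter at least $r/6$ whose time intervals have disjoint interiors.
\end{lemma}

\begin{proof}
We construct nested sub-paths $\gamma=\gamma_0,\gamma_1,\dots,\gamma_N$ whose diameters satisfy $D_i\ge r(1+\eta)^{-i}\ge r/2$. Given $\gamma_i$ with $i<N$, we first shorten it so that its endpoints $a,b$ are at distance $D_i$. This path is not $\eta$-straight. So it has two points $y,z$ whose coordinates in the direction orthogonal to $[a,b]$ differ by more than $D_i/(1+\eta)\ge2D_i/3$. One of them, say $y$, is at distance at least $D_i/3$ from the line through $a$ and $b$.

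Let $\gamma_{i+1}$ be the sub-path between $y$ and $z$. Its diameter is at least $D_i/(1+\eta)$. Let $\gamma'_i$ be the sub-path from $y$ to the endpoint of $\gamma_i$ that lies on the other side of $y$ from $z$ in the time order. Its diameter is at least $D_i/3\ge r/6$, and its time interval meets that of $\gamma_{i+1}$ in one point. The paths $\gamma'_0,\dots,\gamma'_{N-1}$ have the desired properties.
\end{proof}

\subsection{Definition of short points}

Let $\eps\in(0,1)$. We set
\[
\Lambda=10^5,\qquad N=\lceil\Lambda^{3/\eps}\rceil,
\]
and choose $\eta\in(0,1/2]$ such that $(1+\eta)^N\le2$. Let $\beta$ and $\mathcal R$ be given by Lemma \ref{lem:net}. Given a large $R$, put
\[
r_0=10R^{1-\eps},\qquad r_j=\Lambda^jr_0,\qquad K_j=N^jr_0/2,
\]
and let $J$ be the largest integer such that $r_J\le R$.

\begin{definition}
A point $x$ is \emph{$j$-short} if $\{|f|\le e^{-r_j}\}$ contains a path that starts in $B(x,r_j)$, has diameter exactly $r_j$ and has length at most $K_j$. Let $p_j$ be the probability that $0$ is $j$-short.
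\end{definition}

Such a path is contained in $B(x,2r_j)$. By the Arzel\`a--Ascoli theorem, being $j$-short is a closed condition on the restriction of $f$ to this disc. Since $K_0<r_0$, we have $p_0=0$. The top scale behaves in the opposite way.

\begin{lemma}\label{lem:top-scale}
There is an absolute constant $c_1>0$ such that $p_J\ge c_1$ if $R$ is large enough.
\end{lemma}

\begin{proof}
By the Kac--Rice formula, the expected length of $\{f=0\}\cap B(Mr_J)$ is at most $Cr_J^2$. By \eqref{eq:half} and Markov's inequality, with probability at least $1/4$ this set contains a path of diameter $r_J$ and length at most $4CR^2$. Moreover,
\[
K_J\ge N^J\ge(\Lambda^J)^{3/\eps}\ge\big(R^\eps/(10\Lambda)\big)^{3/\eps},
\]
which exceeds $4CR^2$ for large $R$. The disc $B(Mr_J)$ is covered by $O(M^2)$ discs of radius $r_J$, so the lemma follows from a union bound.
\end{proof}

\subsection{The renormalization inequality}

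For $1\le j\le J$, let $S_j$ be the union of two events: the exceptional event of Lemma \ref{lem:flow} for the disc $B(3r_j)$, and the event that $\{f=0\}$ crosses some rectangle of $r_j\mathcal R$ in the long direction. Assume that $R$ is so large that $\beta r_j\ge1$ and $e^{-r_j}\le(3r_j)^{-9}$ for all $j$. By Lemmas \ref{lem:flow} and \ref{lem:net}, outside $S_j$,
\begin{equation}\label{eq:nostraight}
\{|f|\le e^{-r_j}\}\cap B(2r_j)\text{ contains no $\eta$-straight path with diameter in }[r_j/6,r_j].
\end{equation}

\begin{proposition}\label{prop:renorm}
There exist absolute constants $C_1,a>0$ such that, for $R$ large and $1\le j\le J$,
\[
p_j\le\Pro[S_j]+C_1\big(p_{j-1}+e^{-r_0}\big)^{1+a}+C_1e^{-r_0}.
\]
\end{proposition}

\begin{proof}
Write $r=r_{j-1}$ and $k=k(2r)$, so that $8r\le k\le9r$. Let $X=r\Z^2\cap B(3r_j)$. We say that $x\in X$ is \emph{marked} if $\{|f|\le e^{-r_j}\}$ contains a path that starts in $B(x,r)$, has diameter exactly $r$ and has length at most $K_{j-1}$.

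\begin{claim}\label{cl:triangle}
If $0$ is $j$-short and $S_j$ does not occur, then three marked points form a triangle of width at least $50k$.
\end{claim}

\begin{proof}
Assume that there is no such triangle. Then all the marked points are within distance $50k\le450r$ of some line $L$. Indeed, this is clear if there are at most two of them, and otherwise we take the line through two marked points at maximal distance.

Let $\gamma$ be a path showing that $0$ is $j$-short. By \eqref{eq:nostraight} and Lemma \ref{lem:fold}, it has $N$ sub-paths of diameter at least $r_j/6$ whose time intervals have disjoint interiors. Let $\gamma'$ be one of them. It is not $\eta$-straight, so by Lemma \ref{lem:strip} it has a point $y$ at distance more than $r_j/36>451r$ from $L$. Choose $x\in r\Z^2$ such that $y\in B(x,r)$. Then $x\in X$, and $x$ is not marked because it is at distance more than $450r$ from $L$.

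Since $\gamma'$ has diameter at least $2r$, it has a sub-path that starts at $y$ and has diameter exactly $r$. As $x$ is not marked, this sub-path has length more than $K_{j-1}$. Summing over the $N$ choices of $\gamma'$ shows that $\gamma$ has length more than $NK_{j-1}=K_j$, which is a contradiction.
\end{proof}

It remains to bound the probability that three given points are marked. Let $E_x$ be the event obtained from the definition of a marked point by replacing the set $\{|f|\le e^{-r_j}\}$ with
\[
\{|f_{x,2r}|\le e^{-r_j}+e^{-2r}\}.
\]
This event is measurable with respect to $f_{x,2r}$. Suppose that $\Delta_{x,2r}\le e^{-2r}$. If $x$ is marked, then $E_x$ occurs. If $E_x$ occurs, then $x$ is $(j-1)$-short, because $e^{-r_j}+2e^{-2r}\le e^{-r}$. By Lemma \ref{lem:approx}, the condition on $\Delta_{x,2r}$ fails with probability at most $4e^{-12r}\le e^{-r_0}$. In particular,
\[
\Pro[E_x]\le p_{j-1}+e^{-r_0}.
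\]
Any two points of $X$ are at distance at most $6\Lambda r\le\Lambda k$. Define $a>0$ by $1+a=3/(3-\Lambda^{-2})$. By Lemma \ref{lem:three}, three points of $X$ that form a triangle of width at least $50k$ are all marked with probability at most
\[
(p_{j-1}+e^{-r_0})^{1+a}+3e^{-r_0}.
\]
The number of triples in $X$ is bounded by an absolute constant, so the proposition follows from Claim \ref{cl:triangle}.
\end{proof}

\subsection{Proof of the theorem}

Choose an absolute constant $\delta\in(0,c_1)$ such that $C_1(2\delta)^{1+a}\le\delta/3$. We prove Item ii) of Theorem \ref{thm:cross} with
\[
\rho=1+\eta/2\qquad\text{and}\qquad c=\frac{\delta}{6|\mathcal R|}.
\]
Assume that $\Pro[\Nod(\rho s,s)]<c$ for every $s\in[R^{1-\eps},R]$. For $1\le j\le J$, the short side of every rectangle of $r_j\mathcal R$ belongs to this interval. So, if $R$ is large enough,
\[
\Pro[S_j]\le Cr_0^{-2}+c\,|\mathcal R|\le\delta/3.
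\]
We can also assume that $e^{-r_0}\le\delta$ and $C_1e^{-r_0}\le\delta/3$. Proposition \ref{prop:renorm} then shows that $p_{j-1}\le\delta$ implies $p_j\le\delta$. Since $p_0=0$, we get $p_J\le\delta<c_1$. This contradicts Lemma \ref{lem:top-scale}. \qed

\section{A criterion for boundedness}\label{sec:criterion}

In this section we prove Proposition \ref{prop:criterion} by a second moment argument. Constants may depend on $\rho$. For $j\ge3$, let $R_j=2^j$ and $r_j=2\rho R_j$. Let $G_j(x)$ be the indicator of the event that
\[
\{f_{x,r_j}>e^{-r_j}\}\cap\big(B(x,r_j)\setminus B(x,R_j-2)\big)
\]
contains a closed path with non-zero winding number around $x$, and let $b_j=\E[G_j(0)]$. Two closed paths that are $1$-close, one of which avoids $B(R_j)$, have the same winding number around $0$. So Lemmas \ref{lem:flow} and \ref{lem:approx} give, for large $j$,
\[
b_j\ge\Pro[\Circ(R_j,\rho)]-Cr_j^{-2}.
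\]
Hence $\sum_jb_j=\infty$.

\medskip

Let $\nu_j$ be the uniform probability measure on $B(R_j/2)$ and let $F_j=\int G_j\,d\nu_j$. For $i\le j$, stationarity gives
\[
\Cov(F_i,F_j)=\int\Cov\Big(\int G_i(y-x)\,\nu_j(dx),\ G_j(0)\Big)\,\nu_i(dy).
\]
By \eqref{eq:variance} and stationarity, the inner integral has variance at most $C2^{i-j}b_i$. Therefore
\[
|\Cov(F_i,F_j)|\le C2^{(i-j)/2}\sqrt{b_ib_j}\le C2^{(i-j)/2}(b_i+b_j),
\]
and $\Var(\sum_{j\le J}F_j)\le C\sum_{j\le J}b_j$ for every $J$. Since $\E[F_j]=b_j$, Chebyshev's inequality shows that $\sum_jF_j=\infty$ a.s.

\medskip

On the other hand, $\sum_j\nu_j\{x:\Delta_{x,r_j}>e^{-r_j}\}$ has finite expectation by Lemma \ref{lem:approx}. So a.s.\ there are infinitely many $j$ for which some $x\in B(R_j/2)$ satisfies both $G_j(x)=1$ and $\Delta_{x,r_j}\le e^{-r_j}$. For such a $j$, the set $\{f>0\}$ contains a closed path that separates $B(R_j/2-2)$ from infinity. Thus $\{f\le0\}$ a.s.\ has no unbounded component. The same holds for $\{f\ge0\}$ because $-f$ has the same law as $f$. \qed

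\appendix

\section{Proof of the Brascamp--Lieb inequality}\label{app:BL}

The following proof of Lemma \ref{lem:BL} is due to Lehec \cite{Leh}. We may replace $H$ by the finite-dimensional space spanned by the ranges of the $\Pi_i$. By approximation, we may also assume that $g_i=e^{F_i}$ with $F_i$ bounded. Let $W$ be a standard Brownian motion in $H$. The Bou\'e--Dupuis formula \cite{BD} states that, for every bounded Borel function $F$,
\[
\log\E\big[e^{F(W_1)}\big]=\sup_v\ \E\Big[F\Big(W_1+\int_0^1v_t\,dt\Big)-\frac12\int_0^1\|v_t\|^2dt\Big],
\]
where $v$ ranges over square-integrable progressively measurable processes.

Apply this to $F=\sum_ic_iF_i\circ\Pi_i$. Since $\|v_t\|^2\ge\sum_ic_i\|\Pi_iv_t\|^2$, the expectation inside the supremum is at most
\[
\sum_ic_i\,\E\Big[F_i\circ\Pi_i\Big(W_1+\int_0^1\Pi_iv_t\,dt\Big)-\frac12\int_0^1\|\Pi_iv_t\|^2dt\Big].
\]
By the same formula, applied to $F_i\circ\Pi_i$ and the process $\Pi_iv$, this is at most $\sum_ic_i\log\E[e^{F_i(\Pi_iW_1)}]$. \qed

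\section{A topological lemma}

\begin{lemma}\label{lem:top}
Let $X$ be a closed Euclidean disc or a round sphere, of radius at least $r$, and let $u:X\to\R$ be continuous. If each of $\{u>0\}$ and $\{u<0\}$ contains a path of diameter larger than $2r$, then $\{u=0\}$ has a component of diameter at least $r$.
\end{lemma}

\begin{proof}
The closed set $\{u=0\}$ separates the two paths in $X$. The disc and the sphere have the Phragm\'en--Brouwer property: if a closed set separates two points, then so does one of its components \cite[Chapter II]{Wil}. So some component $Z$ of $\{u=0\}$ separates the two paths.

Assume that $Z$ has diameter $D<r$ and let $z\in Z$. The set $X\setminus B(z,D)$ is connected and disjoint from $Z$. Each of the two paths has diameter larger than $2D$, so it meets this set. Hence $Z$ does not separate them, which is a contradiction.
\end{proof}

\end{document}
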